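\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathcal T}
\newcommand{\KK}{\operatorname{KK}}
\newcommand{\RKK}{\mathcal R\!\operatorname{KK}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\begin{document}
\title[Fibrations which are not purely infinite]{Fibrations with fibre $\OO_2$\\ which are not purely infinite}
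\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable unital continuous C*-algebra bundle over the Hilbert cube, with all fibres isomorphic to the Cuntz algebra $\OO_2$, whose section algebra is not purely infinite, not even weakly. This settles a problem of Blanchard and Kirchberg. The bundle is $\RKK$-equivalent to the trivial one, so $\RKK$-theory does not classify bundles of Kirchberg algebras. We also obtain a continuous bundle with fibre $\OO_2\otimes\K$ which has no nonzero projections.
\end{abstract}
\maketitle

\section{Introduction}

Since the Kirchberg algebras (the simple, separable, nuclear, purely infinite C*-algebras) were classified by $\KK$-theory, much work has gone into continuous families of them. Let us first agree on terminology. A \emph{C*-algebra bundle} $A=A(X)$ over a compact metrizable space $X$ is a $C(X)$-algebra as in \cite{Kas}. Its restriction to a closed set $C$ is $A(C)=A/C_0(X\setminus C)A$ and its fibres are the algebras $A_x=A(\{x\})$. It is \emph{continuous} if all functions $x\mapsto\|a_x\|$ are continuous.

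The invariant expected to govern bundles is Kasparov's $\RKK(X;\cdot,\cdot)$. Echterhoff, Nest and Oyono-Oyono \cite{ENO} singled out the \emph{$\RKK$-fibrations}, whose pull-backs to simplices are $\RKK$-equivalent to trivial bundles, and they constructed a Leray-Serre spectral sequence for them. The way back from such $K$-theoretic information to the bundle itself is Kirchberg's theorem \cite{Ki,Ga}: separable, nuclear, stable continuous bundles \emph{which absorb $\OO_\infty$ tensorially} are isomorphic as soon as they are $\RKK$-equivalent. It lies behind the fact, used in \cite[\S 1]{ENO}, that a locally $\RKK$-trivial separable continuous bundle of stable Kirchberg algebras over a finite dimensional base is locally trivial.

The basic problem is therefore whether a bundle of Kirchberg algebras inherits $\OO_\infty$-absorption, or at least pure infiniteness, from its fibres. Blanchard and Kirchberg \cite{BK} proved this for finite dimensional $X$. Under the same assumption, Hirshberg, R\o rdam and Winter \cite{HRW} treated absorption of other strongly self-absorbing algebras, and D\u ad\u arlat \cite{Da1} showed that separable unital bundles with fibre $\OO_2$ are trivial. For general $X$ the problem was left open. It is the nuclear Hausdorff case of the question whether the \emph{locally} purely infinite algebras of \cite{BK} are purely infinite, or at least \emph{weakly} purely infinite in the sense of \cite{KR2}.

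The known examples do not decide it. The bundles of UHF-algebras in \cite{HRW} which do not absorb the Jiang-Su algebra are stably finite. D\u ad\u arlat's non-trivial $\OO_2$-bundle over the Hilbert cube \cite{Da2} is detected by its $K$-theory, and so is consistent with classification. By \cite{BRR} and the recent preprint \cite{PI}, a bundle over an interval with properly infinite fibres need not be properly infinite, but by \cite{BK} this cannot happen for a continuous bundle of Kirchberg algebras. In the positive direction, the preprint \cite{OA} shows that separable nuclear weakly purely infinite algebras absorb $\OO_\infty$. For such algebras, only the step from local to weak pure infiniteness then remains. We do not use these two preprints.

Our main result (Theorem \ref{thm-main} and Corollary \ref{cor-cube}) is that this step fails. \emph{There is a separable unital continuous bundle over the Hilbert cube, with all fibres isomorphic to $\OO_2$, which is $\RKK$-equivalent to the trivial bundle but is not weakly purely infinite. There is also a separable continuous bundle over the Hilbert cube, with all fibres isomorphic to $\OO_2\otimes\K$, which has no nonzero projection.} Thus $\OO_\infty$-absorption cannot be dropped from Kirchberg's theorem, even for $\RKK$-fibrations with a contractible base and with the simplest possible Kirchberg algebra as fibre.

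Like Dixmier and Douady \cite{DD}, Villadsen \cite{V} and R\o rdam \cite{R2}, we use Euler classes on an infinite product. The difficulty is that purely infinite fibres force infinite multiplicities, and a large multiple of a vector bundle on a finite complex has no Euler class. We get around this by letting our operators depend on a vector $v$ of the Hilbert space on which they act. The model is $1-vv^*$, a rank one perturbation of the identity which kills the unit vector $v$. A fixed point theorem (\S\ref{sec-fix}) allows us to take for $v$ the value of any proposed unit section. In \S\ref{sec-abs} we show that such perturbations can be approximately undone by conjugation, after adding a reservoir of constant perturbations. This is a parametrized form of Berg's technique (see \cite{Dav}), in the spirit of the stable uniqueness theorem of \cite{DE}. If the reservoir is twisted by a line bundle, the conjugation still exists locally, while the Euler class keeps the fixed point theorem in force. In \S\ref{sec-con} we iterate this step and pass to a limit in the manner of \cite{BlK}. The final section contains the consequences for classification.

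\section{Some preliminaries}

\subsection{Pure infiniteness and the Cuntz algebra.}
For positive matrices $a,b$ over a C*-algebra we write $a\precsim b$ if $r_k^*br_k\to a$ for some sequence $(r_k)$. A nonzero $a$ is \emph{properly infinite} if $a\oplus a\precsim a$. Following \cite{KR1,KR2} we make the

\begin{defn}
A C*-algebra $A$ is \emph{weakly purely infinite} if there is an $n$ such that $a\otimes 1_n$ is properly infinite for every nonzero $a\in A_+$. It is \emph{purely infinite} if one can take $n=1$.
\end{defn}

\begin{remark}\label{rem-pi}
{\bf (1)} The condition passes to quotients and to larger $n$. Pure infiniteness is invariant under stable isomorphism, and it holds for all algebras which absorb $\OO_\infty$ \cite{KR1}.

{\bf (2)} Let $a$ be a full positive element of a unital algebra $A$ with $a\otimes1_n$ properly infinite. Then $1\precsim a\otimes 1_m\precsim a\otimes 1_n$ for some $m$. Whenever $1\precsim a\otimes 1_n$, there is a column $r$ with $r^*(a\otimes 1_n)r=1$, and $(a\otimes 1_n)^{1/2}rr^*(a\otimes 1_n)^{1/2}$ is a nonzero projection in $M_n(\overline{aAa})$.
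\end{remark}

A \emph{Cuntz pair} is a pair $z=(z_1,z_2)$ with $z_1^*z_1=z_2^*z_2=z_1z_1^*+z_2z_2^*=1$. The \emph{defect} of an arbitrary pair is the largest error in these three relations. We shall use the following known results.

\begin{thm}\label{thm-known}\
\begin{enumerate}
\item Every separable unital exact C*-algebra $D$ embeds unitally into $\OO_2$. If $D$ is also simple and nuclear, then $D\otimes\OO_2\cong\OO_2$ \cite{KP}.
\item A separable unital $A$ contains an asymptotically central sequence of Cuntz pairs if and only if there is an isomorphism $A\to A\otimes\OO_2$, and this can then be chosen approximately unitarily equivalent to $a\mapsto a\otimes 1$ \cite{R1,TW}.
\item For each $\gamma>0$ there is a $\delta>0$ such that every pair of defect at most $\delta$ in a unital C*-algebra is within $\gamma$ of a Cuntz pair \cite{Bl}.
\item (Voiculescu) Let $\pi,\pi'$ be faithful unital representations of a separable $D$ on a separable Hilbert space whose images contain no nonzero compact operator. Then there are unitaries $w_k$ such that, for all $d\in D$, the operators $\pi(d)-w_k\pi'(d)w_k^*$ are compact and tend to $0$ \cite{Dav}.
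\end{enumerate}
\end{thm}

\begin{lem}\label{lem-local}
Let $A(X)$ be a separable unital bundle with nonzero fibres. Suppose that for every finite set in $A$, every $\eps>0$ and every $x\in X$ there are a closed neighbourhood $C$ of $x$ and a unital $C(C)$-linear homomorphism $C(C,\OO_2)\to A(C)$ whose range contains the image of the finite set up to $\eps$. Then $A$ is continuous and all its fibres are isomorphic to $\OO_2$. If one can always take $C=X$, then $A\cong A\otimes\OO_2$ as bundles.
\end{lem}

\begin{proof}
The homomorphisms are isometric on fibres because $\OO_2$ is simple. So near any point, $x\mapsto\|a_x\|$ is within any given $\eps$ of a continuous function, and $A$ is continuous. Each fibre is locally approximated by unital copies of $\OO_2$. Hence it is simple and nuclear and has an asymptotically central sequence of Cuntz pairs, and Theorem \ref{thm-known} shows that it is $\OO_2$. In the last case $A$ itself has such a sequence. An isomorphism as in Theorem \ref{thm-known}(ii) agrees with $a\mapsto a\otimes1$ on the centre, so it is $C(X)$-linear.
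\end{proof}

\subsection{Tame operators.}
Fix a separable infinite dimensional Hilbert space $H_0$. Put $H=H_0\otimes\ell^2$, let $B(H_0)$ act on the first factor, and let $(e_i)$ be the standard basis of $\ell^2$. We denote by $\BB$ the closed unit ball of $H$ with the norm topology. A tuple of $k$ vectors is regarded as an operator $\CC^k\to H$, so that $\eta\zeta^*$ is an operator of finite rank and $\eta^*\eta$ is a Gram matrix.

\begin{defn}
Let $P$ be a compact metrizable space. The following spaces consist of bounded continuous functions of $(v,y)\in\BB\times P$ and carry the supremum norm.
\begin{enumerate}
\item The C*-algebra $\F(P)$ of \emph{tame functions} is generated by $C(P)$ and the functions $\langle bv,v\rangle$ and $\langle v,c\rangle$, with $b\in B(H_0)$ and $c\in H$.
\item The closed $\F(P)$-module $\E(P)$ of \emph{tame vector fields} is generated by the $H$-valued functions $bv$ and the constants $c$.
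\item $\J(P)$ is the closed span of the functions $\eta\zeta^*$ with $\eta,\zeta\in\E(P)$, and $\J_0(P)$ consists of its elements which vanish for $v=0$.
\item The \emph{tame operators} are the elements of $\T(P)=C(P,B(H_0))+\J_0(P)$. For $x\in\T(P)$ we call $x^0(y)=x(0,y)$ the \emph{background} of $x$.
\end{enumerate}
\end{defn}

\begin{remark}\label{rem-tame}
{\bf (1)} Inner products of tame vector fields are tame functions, and $\E(P)$ is invariant under $C(P,B(H_0))$. Hence $\J(P)$ is an ideal in the C*-algebra $C(P,B(H_0))+\J(P)$, and $\T(P)$ is a C*-algebra which acts on $\E(P)$.

{\bf (2)} If $\theta\in\F(P)$ and $0\le\theta\le1$, then the substitution $v\mapsto\theta(v,y)v$ preserves each of the above spaces. For each $f$ in one of them, the function $f(\lambda v,y)$ depends continuously on $\lambda\in[0,1]$ for the supremum norm. For $f\in\F(P)$, the set $\{f(v,\cdot):v\in\BB\}$ is relatively compact in $C(P)$. These statements are clear for the generators, and they pass to sums, products and uniform limits.

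{\bf (3)} Call the vector fields $bv$ and $\|v\|c$ \emph{basic}. They satisfy $\eta(\lambda v)=\lambda\eta(v)$ for $\lambda\in[0,1]$. Every $\Delta\in\J_0(P)$ is a uniform limit of functions $\eta\beta\eta^*$, where $\eta$ is a tuple of basic fields and $\beta$ is a matrix over $\F(P)$. Indeed, by (2) we may multiply $\Delta$ by a function of $\|v\|$ which vanishes near $0$, and this function absorbs negative powers of $\|v\|$. It follows that restriction $\J_0(P)\to\J_0(C)$ to a closed subset has dense range, so it is surjective.

{\bf (4)} Given a further Hilbert space $G$, we define $\J^G(P)$ and $\J^G_0(P)$ in the same way, using the module of $(H\oplus G)$-valued functions generated by $\E(P)$ and the \emph{constant} vectors of $G$. The above remains true if we count $\|v\|g$, $g\in G$, among the basic fields.
\end{remark}

\section{A fixed point theorem for tame vector fields}\label{sec-fix}

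Continuous self-maps of $\BB$ need not have approximate fixed points. Tame ones do, and we can impose additional equations as long as they have a nonzero Euler class.

\begin{prop}\label{prop-fix}
Let $W$ be a complex vector bundle with nonzero Euler class over a finite CW-complex $P$. Let $L:\BB\times P\to W$ be continuous with $L(v,y)\in W_y$, and let $\eta\in\E(P)$ with $\|\eta\|\le1$. Then for every $\eps>0$ there is a point $(v,y)$ with
$$L(v,y)=0\quad\text{and}\quad\|\eta(v,y)-v\|<\eps.$$
\end{prop}

\begin{proof}
Let $0<\delta<\min(\eps,1)/5$. After changing $\eta$ by at most $3\delta$, we may assume that $\|\eta\|\le1-2\delta$ and that
$$\eta(v,y)=\sum_{j=1}^m\alpha_j(v,y)(b_jv+c_j),$$
with $\alpha_j\in\F(P)$, $b_j\in B(H_0)$ and $c_j\in H_0\otimes\operatorname{span}(e_1,\dots,e_k)$. Write $\alpha=(\alpha_1,\dots,\alpha_m)$. For $t\in\CC^m$ put $b(t)=\sum t_jb_j$ and $c(t)=\sum t_jc_j$. Let $\Omega\subseteq\CC^m$ be the open set on which $r(t)=(1-b(t))^{-1}$ exists.

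Choose a locally finite partition of unity $(\varphi_i)_{i>k}$ on $\Omega$ and unit vectors $\zeta_i\in H_0$ such that $\|r(t)\zeta_i\|\ge\|r(t)\|/2$ on the support of $\varphi_i$. For $t\in\Omega$ put
$$\zeta(t)=\sum_{i>k}\varphi_i(t)^{1/2}\zeta_i\otimes e_i,\qquad v(t)=r(t)\big(c(t)+\delta\zeta(t)\big).$$
Then $\zeta(t)$ is a unit vector, and $\|v(t)\|\ge\delta\|r(t)\|/2$ by orthogonality. Since $\|r(t)\|$ tends to infinity at the boundary of $\Omega$, the set $\Omega_1=\{t\in\Omega:\|v(t)\|\le1\}$ is closed in $\CC^m$. It contains $0$, and $\|v(t)\|=1$ on its boundary. Let $\chi:[0,1]\to[0,1]$ be continuous with $\chi=1$ on $[0,1-\delta]$ and $\chi(1)=0$. We obtain a bounded continuous map $\Phi:\CC^m\times P\to\CC^m$ by
$$\Phi(t,y)=\chi(\|v(t)\|)\,\alpha(v(t),y)\ \text{ for }t\in\Omega_1,\qquad\Phi(t,y)=0\ \text{ otherwise}.$$

Let $D\subseteq\CC^m$ be a closed ball around $0$ of radius larger than $\sup|\Phi|$. Extend $L(v(t),y)$ from $(\Omega_1\cap D)\times P$ to a section $\tilde L$ of $W$ over $D\times P$. On $\partial D\times P$ the sections $(\lambda\tilde L,t-\lambda\Phi)$ of $W\oplus\CC^m$ have no zeros for $0\le\lambda\le1$. So they all have the same relative Euler class in $H^*(D\times P,\partial D\times P)$. For $\lambda=0$ this class is the product of the generator of $H^{2m}(D,\partial D)$ with the Euler class of $W$, which is nonzero. Hence there is a point with $\tilde L(t,y)=0$ and $t=\Phi(t,y)$.

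We have $t\in\Omega_1$, since otherwise $t=0\in\Omega_1$. Thus $v=v(t)$ satisfies $L(v,y)=0$ and
$$v=b(t)v+c(t)+\delta\zeta(t)=\chi(\|v\|)\eta(v,y)+\delta\zeta(t).$$
This gives $\|v\|\le1-\delta$. So $\chi(\|v\|)=1$ and $\|v-\eta(v,y)\|=\delta$.
\end{proof}

\section{The absorption of tame perturbations}\label{sec-abs}

By a \emph{tame tuple} $x$ we mean a finite tuple of self-adjoint tame operators. Operations on tuples are performed entrywise, the norm of a tuple is the largest norm of an entry, and we always write $\Delta=x-x^0$. We first show that $\Delta$ can be removed by conjugation once we add finitely many values of $x$.

\begin{lem}\label{lem-abs}
Let $x$ be a tame tuple over $P$ and let $\eps>0$. Then there are $v_1,\dots,v_n\in\BB$ and a unitary $U\in1+\J_0^G(P)$, where $G=H^n$, such that
$$\|U(x^0\oplus R)U^*-x\oplus R\|\le\eps,\qquad\text{where}\quad R(y)=\bigoplus_{i=1}^nx(v_i,y).$$
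\end{lem}

\begin{proof}
Choose $m$ such that consecutive members of the sequence $x_{[j]}(v,y)=x(jv/m,y)$, $0\le j\le m$, differ by at most $\eps/3$. Put $\Delta_j=x_{[j]}-x^0$ and
$$T=\diag(x_{[0]},x_{[1]},\dots,x_{[m]}),\qquad T'=\diag(x_{[m]},x_{[1]},\dots,x_{[m]}).$$
A cyclic permutation matrix $\pi$ satisfies $\|\pi T-T'\pi\|\le\eps/3$. Write $\pi=e^{ih}$ with a self-adjoint scalar matrix $h$. Let $\delta>0$. In this proof $\approx$ denotes an error bounded by a multiple of $\delta$, with a constant depending only on $x$, $m$ and $h$.

A quasicentral approximate unit provides a positive contraction $k\in\J(P)$ with $[k,x^0]\approx0$ and $k\Delta_j\approx\Delta_j$. Then $[k,x_{[j]}]\approx0$ for all $j$. Choose tuples $\eta,\zeta$ of tame vector fields with $\eta\zeta^*\approx k$. For $w\in\BB$ put
\begin{align*}
V_w(v,y)&=\eta(w,y)\zeta(v,y)^*,\\
E_{w,j}(v,y)&=V_w(v,y)x_{[j]}(v,y)-x_{[j]}(w,y)V_w(v,y)\\
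&=\eta(w,y)(x_{[j]}\zeta)(v,y)^*-(x_{[j]}\eta)(w,y)\zeta(v,y)^*.
\end{align*}
Let $\gamma(w,y)$ be the Gram matrix of all vectors occurring in $\eta(w,y)$ and in the $(x_{[j]}\eta)(w,y)$. The operators $V_w^*V_w$ and $E_{w,j}^*E_{w,j}$ depend on $w$ only through $\gamma(w,y)$, and they do so linearly, with bounded coefficients. For $w=v$ we have $V_w^*V_w\approx k^2$ and $E_{w,j}\approx0$. Hence there is a $\delta'>0$ such that these two relations hold at all points $(v,y)$ with $\|\gamma(w,y)-\gamma(v,y)\|<2\delta'$.

By Remark \ref{rem-tame}(2) there are $w_1,\dots,w_l\in\BB$ such that each $\gamma(v,\cdot)$ is within $\delta'$ of some $\gamma(w_i,\cdot)$. Normalizing the functions $(2\delta'-\|\gamma(w_i,y)-\gamma(v,y)\|)_+$ gives a tame partition of unity $\varphi_1,\dots,\varphi_l$. The column $V=(\varphi_i^{1/2}V_{w_i})_i$, with values in $B(H,H^l)$, satisfies
$$V^*V\approx k^2,\qquad Vx_{[j]}\approx R_jV,\qquad\text{where}\quad R_j(y)=\bigoplus_ix(jw_i/m,y).$$
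Put $R=R_1\oplus\dots\oplus R_m$, acting on $G=H^{lm}$, and let $\mathbf V=\diag(k,V,\dots,V)$, with values in $B(H^{m+1},H\oplus G)$. Then
$$\mathbf V^*\mathbf V\approx1\otimes k^2,\qquad\mathbf VT\approx(x^0\oplus R)\mathbf V,\qquad\mathbf VT'\approx(x\oplus R)\mathbf V.$$
Define $U=\exp(i\mathbf Vh\mathbf V^*)$. The vectors $\eta(w_i,y)$ do not depend on $v$, so $U\in1+\J^G(P)$. Expanding the exponential gives
$$U\approx1+\mathbf Vg\mathbf V^*,\qquad g=\sum_{r\ge1}\frac{(ih)^r}{r!}\otimes k^{2r-2}.$$
The operator $g$ approximately commutes with $X=1\otimes x^0$. On the differences $T-X$ and $T'-X$ it acts, from either side, approximately as $\pi-1$. Since $\pi$ commutes with $X$, we get
$$gT-T'g\approx(\pi-1)(T-X)-(T'-X)(\pi-1)=\pi T-T'\pi+(\Delta\oplus0).$$
As $k\Delta k\approx\Delta$, it follows that
$$U(x^0\oplus R)-(x\oplus R)U\approx-(\Delta\oplus0)+\mathbf V(gT-T'g)\mathbf V^*\approx\mathbf V(\pi T-T'\pi)\mathbf V^*.$$
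For small $\delta$ the left hand side thus has norm at most $\eps/2$. In particular $U(0,y)$ commutes with $x^0(y)\oplus R(y)$ up to $\eps/2$. Replacing $U(v,y)$ by $U(v,y)U(0,y)^*$ finishes the proof.
\end{proof}

We now place infinitely many copies of $R$ inside $H$ itself. These are switched off in the directions occupied by $v$, except for finitely many copies which are twisted by a line bundle. Call $D\subseteq B(H_0)$ \emph{admissible} if it is a separable unital nuclear C*-subalgebra which acts with infinite multiplicity. Points of $\CP^N$ are lines $\ell\subseteq\CC^{N+1}$.

\begin{prop}\label{prop-step}
Let $x$ be a tame tuple over $P$ whose background takes values in an admissible algebra $D$. Let $\eta_0$ be a tuple of basic fields and let $\eps>0$. Then there are $N\ge1$, an admissible $D'\supseteq D$, a tame tuple $x'$ of the same length over $P'=P\times\CP^N$ with background in $D'$, and a continuous map $L$ on $\BB\times P'$ with $L(v,y,\ell)\in\ell^{\oplus N}$, such that the following hold.
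\begin{enumerate}
\item If $L(v,y,\ell)=0$, then $\|(x'(v,y,\ell)-x(v,y))\eta_0(v)\|\le\eps$.
\item The background $x'^0(y,\ell)$ is independent of $\ell$ and is unitarily equivalent to a direct sum of tuples $x(v_i,y)$.
\item There are a Cuntz pair $z$ in $D'$ and a tuple $q$ of $*$-polynomials with coefficients in $C(P)$ such that $\|x'^0-q(z)\|\le\eps$.
\item Let $C\subseteq\CP^N$ be closed, let $\OO$ be $\CC$ or $\OO_\infty$, and let $\tau:C\to\CC^{N+1}\otimes\OO$ be a continuous column with $\tau(\ell)\in\ell\otimes\OO$ and $\tau^*\tau=1$. Then there is a unitary $U_\tau\in1+\J_0(P\times C)\otimes\OO$ such that, over $P\times C$,
$$\|x'\otimes1-U_\tau(x'^0\otimes1)U_\tau^*\|\le\eps.$$
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1: Choices.}
Apply Lemma \ref{lem-abs} with $\eps/5$ to get $v_1,\dots,v_n$, $G=H^n$ and $U$. For $\lambda\in[0,1]$ put
$$R_\lambda(y)=\bigoplus_ix(\lambda v_i,y),\qquad\Theta(\lambda,y)=\bigoplus_iU(\lambda v_i,y)U(v_i,y)^*.$$
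We regard $\Theta$ as acting on $(H\oplus G)^n=G\oplus G^n$. The functions $R_\lambda-R_0$ and $\Theta-1$ are norm continuous in $(\lambda,y)$ and have compact values. Moreover $\Theta(1,y)=1$ and
\begin{equation}\label{eq-theta}
\|\Theta(\lambda,y)(R_1\oplus R_1^{\oplus n})\Theta(\lambda,y)^*-R_\lambda\oplus R_1^{\oplus n}\|\le2\eps/5.
\end{equation}

By Remark \ref{rem-tame}, we can approximate $U-1$ and $\Delta\oplus0$ as well as we like by functions
\begin{equation}\label{eq-S}
S\beta S^*,\qquad S(v)=\eta(v)\oplus\|v\|\iota_F.
\end{equation}
Here $\eta=(\eta_1,\dots,\eta_a)$ is a tuple of basic fields containing $\eta_0$, the map $\iota_F$ is the inclusion of a nonzero finite dimensional subspace $F\subseteq G$, and $\beta$ is a matrix over $\F(P)$. Having fixed these approximations, we choose $\delta>0$. We enlarge $F$, extending the matrices $\beta$ by zero, so that the projection $P_F$ onto $F$ satisfies
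\begin{equation}\label{eq-F}
\|(R_\lambda(y)-R_0(y))(1-P_F)\|\le\delta\quad\text{for all }\lambda,y.
\end{equation}
From now on $\approx$ denotes an error which can be made uniformly as small as we like, by choosing first the approximations \eqref{eq-S} and then $\delta$.

{\bf Step 2: Definition of $x'$ and $L$.}
Since $D$ has infinite multiplicity, we can identify $H_0$ with $G\otimes\ell^2$ as a representation of $D$. Then $H=G\otimes E$ with $E=\ell^2\otimes\ell^2$, we have $x^0=R_0\otimes1$, and $B(G)\otimes1\subseteq B(H_0)$. Put
$$d=a\dim F,\qquad r=1+nd,\qquad N=rd,\qquad\kappa=\delta/d.$$
Let $\tilde Y(v):\CC^d\to E$ be the tuple of vectors $(g^*\otimes1)\eta_j(v)$, where $1\le j\le a$ and $g$ runs through an orthonormal basis of $F$. Fix a copy of $\CC^{N+1}\otimes\CC^r$ in $E$, and let $Q_\ell$ be the projection onto $\ell\otimes\CC^r$. Put
$$L(v,y,\ell)=Q_\ell\tilde Y(v),\qquad Y(v,\ell)=(1-Q_\ell)\tilde Y(v).$$
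Thus $L$ takes values in $\operatorname{Hom}(\CC^d,\ell\otimes\CC^r)=\ell^{\oplus N}$. The matrices $L^*L$ and $Y^*Y$ have tame entries, and $g\otimes Y$ is a tuple of tame vector fields over $P'$ for each $g\in G$.

Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,\kappa^2/2]$ and to $0$ on $[\kappa^2,\infty)$. Put
$$\theta=\chi(\|L\|^2)\in\F(P'),\qquad e=\chi(YY^*)\in B(E).$$
The operator $e$ has finite spectrum and is the identity on $\ell\otimes\CC^r$. Denoting its spectral projections by $1_{\{\lambda\}}(e)$, we define
$$\rho=\sum_\lambda R_\lambda(y)\otimes1_{\{\lambda\}}(e),\qquad x'(v,y,\ell)=\rho+\Delta(\theta v,y).$$
For $v=0$ we have $e=1$, so $x'^0=R_1\otimes1$.

Let us check that $x'$ is tame. The function $R_\lambda(y)-R_1(y)$ is a uniform limit of sums of terms $f(\lambda)\alpha(y)gg'^*$, where $f$ and $\alpha$ are continuous, $f(1)=0$ and $g,g'\in G$. For such $f$ the function $\tilde f(t)=f(\chi(t))/t$ vanishes near $0$, and
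\begin{equation}\label{eq-tame}
gg'^*\otimes f(e)=(g\otimes Y)\tilde f(Y^*Y)(g'\otimes Y)^*\in\J_0(P').
\end{equation}
Hence $\rho-R_1\otimes1\in\J_0(P')$. Also $\Delta(\theta v,y)\in\J_0(P')$ by Remark \ref{rem-tame}(2).

{\bf Step 3: Proof of (i)--(iii).}
Assertion (ii) is clear. The background $x'^0$ takes values in the admissible algebra $D_1=D+\K(G)\otimes1$. Write $H_0=H_1\otimes\ell^2$ in such a way that $D_1$ acts on $H_1$, and does so with infinite multiplicity. By parts (i) and (iv) of Theorem \ref{thm-known}, there is a unital copy $\OO_2\subseteq B(H_1)$ such that $D_1\subseteq\OO_2+\K(H_1)$ and all values of $x'^0$ are within $\eps/2$ of $\OO_2$. Put $D'=(\OO_2+\K(H_1))\otimes1$. A partition of unity on $P$ now gives (iii).

Let $\Pi$ be the range projection of $e$. Then $\rho-x^0=(\rho-x^0)(1\otimes\Pi)$ and $\|\Pi Y\|\le\kappa$. At a point where $\theta>0$ we have $\|L\|\le\kappa$. So $\|\Pi\tilde Y\|\le2\kappa$, and hence $\|(P_F\otimes\Pi)\eta\|\le2\kappa\sqrt d\le2\delta$. Together with \eqref{eq-F} this shows that
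\begin{equation}\label{eq-apart}
\|(\rho-x^0)\eta\|\le\delta\|\eta\|+4\delta\|x\|\qquad\text{wherever }\theta>0.
\end{equation}
If $L=0$, then $\theta=1$ and $x'-x=\rho-x^0$. This proves (i).

{\bf Step 4: Proof of (iv).}
Suppose first that $\OO=\CC$. Since $\CC^r=\CC\oplus(\CC^n\otimes\CC^d)$, tensoring with $\tau(\ell)$ gives isometries
$$f_0:\CC\to\ell\otimes\CC^r,\qquad f_1:\CC^n\otimes\CC^d\to\ell\otimes\CC^r,$$
which depend continuously on $\ell\in C$. We use $f_0$ to compare $x'$ with $\rho$, and $f_1$ to compare $\rho$ with $x'^0$.

Define $\Gamma:H\oplus G\to H$ by $\Gamma(\xi,g)=\xi+g\otimes f_0$, so that $\|\Gamma\|^2\le2$. Put
$$u=U(\theta v,y)-1,\qquad\Delta'=\Delta(\theta v,y),\qquad U_1=1+\Gamma u\Gamma^*.$$
Then $U_1\in1+\J_0(P\times C)$. Where $\theta=0$ we have $U_1=1$ and $x'=\rho$, so consider the points where $\theta>0$. Since $S(\theta v)=\theta S(v)$, both $u$ and $\Delta'\oplus0$ are still approximated by functions of the form \eqref{eq-S}, with the same bounds.

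The matrix $S^*(\Gamma^*\Gamma-1)S$ is off-diagonal, and each of its two blocks has $d$ entries of modulus at most $\|L\|\le\kappa$. So its norm is at most $\delta$. Next, put $X=x^0\oplus R_1$. Since $\rho(g\otimes f_0)=R_1g\otimes f_0$, we have $(\rho\Gamma-\Gamma X)(\xi,g)=(\rho-x^0)\xi$. By \eqref{eq-apart} and the choice of $\delta$, we conclude that
$$w'(\Gamma^*\Gamma-1)w\approx0,\qquad\rho\Gamma w\approx\Gamma Xw\qquad\text{for all }w,w'\in\{u,u^*,\Delta'\oplus0\}.$$
As $1+u$ is unitary, the first relation gives $U_1^*U_1\approx1\approx U_1U_1^*$. Using both relations and the identity $\Delta'=\Gamma(\Delta'\oplus0)\Gamma^*$, we get
$$U_1\rho-(\rho+\Delta')U_1\approx\Gamma\big((1+u)X-(X+(\Delta'\oplus0))(1+u)\big)\Gamma^*.$$
By the choice of $U$, the right hand side has norm at most $2\eps/5$. Replacing $U_1$ by the unitary in its polar decomposition, we obtain a unitary in $1+\J_0(P\times C)$ with $\|U_1\rho U_1^*-x'\|\le3\eps/5$.

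For the second comparison let $Y=J|Y|$ be the polar decomposition, and let
$$\Lambda=(1\otimes J,\ 1\otimes f_1):(G\oplus G^n)\otimes\CC^d\to G\otimes E.$$
Since the range of $Y$ is orthogonal to $\ell\otimes\CC^r$, the map $\Lambda$ is isometric on $(G\oplus G^n)\otimes(\ker Y)^\perp$. Hence
$$U_2=1+\Lambda\Big(\sum_{t>0}\big(\Theta(\chi(t),y)-1\big)\otimes1_{\{t\}}(Y^*Y)\Big)\Lambda^*$$
is unitary. Only eigenvalues $t\ge\kappa^2/2$ contribute. So in this formula we may replace $J$ by $Y\psi(Y^*Y)$, where $\psi$ is continuous and $\psi(t)=t^{-1/2}$ for $t\ge\kappa^2/2$. The argument leading to \eqref{eq-tame} then shows that $U_2\in1+\J_0(P\times C)$.

Choose an orthonormal basis of $(\ker Y)^\perp$ consisting of eigenvectors of $Y^*Y$. If $w$ is a basis vector with eigenvalue $t$, then the subspace $\Lambda((G\oplus G^n)\otimes w)$ reduces $x'^0$, $\rho$ and $U_2$. These act on it as $R_1\oplus R_1^{\oplus n}$, $R_{\chi(t)}\oplus R_1^{\oplus n}$ and $\Theta(\chi(t),y)$, respectively. On the orthogonal complement of all these subspaces we have $\rho=x'^0$ and $U_2=1$. By \eqref{eq-theta} it follows that $\|U_2x'^0U_2^*-\rho\|\le2\eps/5$. So $U_\tau=U_1U_2$ has the required property.

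For $\OO=\OO_\infty$, represent $\OO$ faithfully on a Hilbert space $M$ and tensor all spaces with $M$. Then $f_0$ and $f_1$ become isometries from $M$ and $\CC^n\otimes\CC^d\otimes M$ into $\ell\otimes\CC^r\otimes M$, with matrix coefficients in $\OO$. All other operators are tensored with $1_M$. The same formulas define $U_1,U_2\in1+\J_0(P\times C)\otimes\OO$. The estimates are unchanged, since they used only that $f_0$ and $f_1$ are isometries into this subspace.
\end{proof}

\section{The construction of the bundle}\label{sec-con}

Fix an admissible algebra $D_0\subseteq B(H_0)$ generated by a Cuntz pair, and a positive $b\in D_0$ with spectrum $[0,1]$. Fix also isometries $s_1,s_2,\ldots\in B(H_0)$ with orthogonal ranges. For $n\ge1$ put
$$\eta_n(v)=(s_1^*v,\dots,s_n^*v),\qquad c_n=(1+25n^2\eta_n\eta_n^*)^{-1},\qquad p_n=c_nbc_n.$$
Then $p_n$ is a tame positive contraction with background $b$. Since $\sqrt t/(1+25n^2t)\le1/(10n)$ for $t\ge0$, we have
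\begin{equation}\label{eq-p}
\|p_n(v)\eta_n(v)\|\le\frac1{10n}.
\end{equation}

We construct spaces $P_s=\CP^{N_1}\times\dots\times\CP^{N_s}$ and tame tuples $x^{(s)}$ over $P_s$ of increasing length. Their backgrounds lie in admissible algebras $D_0\subseteq D_1\subseteq\cdots$. The construction depends on numbers $0<\eps_s\le2^{-s}/(20s)$, which are specified below. We start with a point $P_0$ and with the constant tuple $x^{(0)}$ formed by the real and imaginary parts of the generating Cuntz pair of $D_0$.

At stage $s\ge1$ we append $p_s$ to $x^{(s-1)}$ and apply Proposition \ref{prop-step} with $\eta_s$ and $\eps_s$. This gives $N_s$, $D_s$, a tuple $x'$ over $P_s$, a map $L_s$, a Cuntz pair $z$ and polynomials $q$. By Theorem \ref{thm-known}(iii) there is a $\delta_s>0$ such that every pair $Z'$ of defect at most $\delta_s$ in a unital $C(P_s)$-algebra admits a Cuntz pair $Z''$ with $\|q(Z')-q(Z'')\|\le\eps_s$.

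Next we choose finitely many \emph{charts} $(O,g,C,\OO,\tau)$. Here $C$, $\OO$ and $\tau$ are as in Proposition \ref{prop-step}(iv), and $g:\CP^{N_s}\to[0,1]$ is a continuous function supported in $C$ and equal to $1$ on the open set $O$. We take charts with $\OO=\CC$ whose sets $O$ cover $\CP^{N_s}$, which is possible because the tautological line bundle is locally trivial. We add one global chart with $\OO=\OO_\infty$ and $O=C=\CP^{N_s}$. For this chart we put
$$\tau(\ell)=\sum_{i=0}^{N_s}\xi_i(\ell)\otimes t_i,$$
where $\xi_i(\ell)$ is the projection of the $i$th basis vector onto $\ell$ and the $t_i$ are the generating isometries of $\OO_\infty$. For each chart, the pair
$$Z=gU_\tau(z\otimes1)U_\tau^*$$
has its entries in $gz\otimes1+\J_0(P_s)\otimes\OO$. Over $P_{s-1}\times O$ it is a Cuntz pair with $\|x'\otimes1-q(Z)\|\le2\eps_s$. We approximate $Z$ by a pair $Z'$ in $gz\otimes1+\J_0(P_s)\odot\OO$, with the algebraic tensor product, so that
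\begin{equation}\label{eq-chart}
\operatorname{defect}(Z')<\delta_s\quad\text{and}\quad\|x'\otimes1-q(Z')\|<3\eps_s
\end{equation}
for the supremum norm over $\BB\times P_{s-1}\times O$. Finally, $x^{(s)}$ is obtained by appending to $x'$, for all charts, the real and imaginary parts of $gz$ and of the finitely many elements of $\J_0(P_s)$ which occur in $Z'$. The inequalities \eqref{eq-chart} are then norm inequalities for polynomials in $x^{(s)}$ with coefficients in $C(P_s)\odot\OO$.

Let $t>s$, and let $y\in P_t$ have image $y_s\in P_s$. Parts (ii) and (iv) of Proposition \ref{prop-step} give by induction:
\begin{itemize}
\item[$(*)$] The initial segment of $x^{(t)}(v,y)$ which corresponds to $x^{(s)}$ is within $\sum_{r>s}\eps_r$ of a tuple that is unitarily equivalent to a direct sum of tuples $x^{(s)}(v_i,y_s)$.
\end{itemize}
So if $\sum_{r>s}\eps_r$ is small enough, the finitely many strict inequalities \eqref{eq-chart} of stage $s$ remain true with $x^{(t)}$ in place of $x^{(s)}$, for all $t>s$. We choose the $\eps_r$ inductively so that this holds for every $s$. We also take $\sum_r\eps_r$ so small that the Cuntz pair of stage $0$ keeps a defect to which Theorem \ref{thm-known}(iii) applies.

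\begin{defn}
Let $X=\prod_{s\ge1}\CP^{N_s}$. By $(*)$, for each position $j$ the sequence $(x_j^{(s)})_s$, which is defined for large $s$, is bounded. It therefore represents an element $x_j$ of
$$\prod_s\T(P_s)\Big/\bigoplus_s\T(P_s).$$
The algebras $C(P_s)$ generate a central copy of $C(X)$ in this quotient. We let $A=A(X)$ be the C*-algebra generated by $C(X)$ and all $x_j$.

We write $p_n^{(s)}$ for the entry of $x^{(s)}$ at the position where $p_n$ was appended, and $\hat p_n\in A$ for the corresponding generator. We put $a_n=(\hat p_n-\frac12)_+$ and $B_n=\overline{a_nAa_n}$.
\end{defn}

\begin{lem}\label{lem-fibres}
The bundle $A$ is continuous, all its fibres are isomorphic to $\OO_2$, and it contains a Cuntz pair. Moreover $A\otimes\OO_\infty\cong A\otimes\OO_\infty\otimes\OO_2$ as bundles, and all fibres of $B_n$ are isomorphic to $\OO_2\otimes\K$.
\end{lem}

\begin{proof}
The fibres are nonzero because $C(X)$ embeds into $A$, and stage $0$ provides a Cuntz pair. Let $x\in X$. Choose a chart of stage $s$ with $\OO=\CC$, and a closed neighbourhood $V$ of $x$ whose image in $\CP^{N_s}$ lies in the set $O$ of this chart. The inequalities \eqref{eq-chart} hold, with $\le$, in $A(V)$. Hence $A(V)$ contains a Cuntz pair $Z''$ such that every generator introduced before stage $s$ is within $4\eps_s$ of the range of the associated homomorphism $C(V,\OO_2)\to A(V)$. As $\eps_s\to0$, Lemma \ref{lem-local} applies to $A$.

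Since $\OO_\infty$ is simple and nuclear, the natural map from $A\otimes\OO_\infty$ to the corresponding quotient of $\prod_s(\T(P_s)\otimes\OO_\infty)$ is injective. The global charts therefore show in the same way that every finite subset of $A\otimes1$ is approximately contained in the range of a unital $C(X)$-linear homomorphism $C(X,\OO_2)\to A\otimes\OO_\infty$. Tensoring with $\OO_\infty$, and using $\OO_\infty\otimes\OO_\infty\cong\OO_\infty$ and $\OO_2\otimes\OO_\infty\cong\OO_2$, we see that the last part of Lemma \ref{lem-local} applies to $A\otimes\OO_\infty$.

By Proposition \ref{prop-step}(ii), each new background is a direct sum of compact perturbations of the previous one, which has infinite multiplicity. By induction, the spectrum of $p_n^{(s)}(0,y)$ thus contains $[0,1]$ for all $s\ge n$ and all $y$. Evaluation at $v=0$ and at the images of $x$ in the spaces $P_s$ defines a unital homomorphism
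\begin{equation}\label{eq-ev}
A_x\to\prod_sB(H)\Big/\bigoplus_sB(H).
\end{equation}
So the spectrum of $(\hat p_n)_x$ contains $[0,1]$, and $0$ is not isolated in the spectrum of $(a_n)_x$. The fibre of $B_n$ at $x$ is therefore a nonzero, non-unital hereditary subalgebra of $\OO_2$. Such an algebra is stable, and hence isomorphic to $\OO_2\otimes\K$ (see \cite[\S 4.1]{R1}).
\end{proof}

\begin{lem}\label{lem-noproj}
Let $n\ge1$ and $y_0\in P_{n-1}$, and put $X'=\{y_0\}\times\prod_{r\ge n}\CP^{N_r}$. Then $M_n(B_n(X'))$ contains no nonzero projection.
\end{lem}

\begin{proof}
Suppose that $q$ is such a projection. It is nonzero in every fibre, because $X'$ is connected and $A$ is continuous. Since $q$ is annihilated by $(\hat p_n-\frac12)_-\otimes1_n$, we have $q(\hat p_n\otimes1_n)q\ge\frac12q$.

Let $P'_s$ be the image of $X'$ in $P_s$. Restriction induces a homomorphism from $A(X')$ to $\prod_s\T(P'_s)/\bigoplus_s\T(P'_s)$, and we represent the image of $q$ by projections $q^{(s)}\in M_n(\T(P'_s))$. The map \eqref{eq-ev} is injective because $A_x$ is simple. So there is an $s\ge n$ such that $q^{(s)}(0,y)\ne0$ for some $y\in P_s'$, and
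\begin{equation}\label{eq-lower}
q^{(s)}(p_n^{(s)}\otimes1_n)q^{(s)}\ge\tfrac25q^{(s)}.
\end{equation}
By connectedness, $q^{(s)}(0,y)\neq0$ for all $y\in P'_s$.

We claim that there is a tame unit vector field in the range of $q^{(s)}$. Choose a finite partition of unity $(\varphi_i)$ on $P'_s$ and vectors $\xi_i\in H_0^n$ with $q^{(s)}(0,y)\xi_i\ne0$ on the support of $\varphi_i$. Then
$$\xi(y)=\sum_i\varphi_i(y)\,q^{(s)}(0,y)\xi_i\otimes e_i$$
is nowhere zero. Take $m$ so large that consecutive projections $q_j(v,y)=q^{(s)}(jv/m,y)$ differ by at most $\frac12$. Then $\|q_m\cdots q_1\xi\|\ge2^{-m}\|\xi\|$ at every point. Normalizing $q_m\cdots q_1\xi$ gives $\zeta=(\zeta_1,\dots,\zeta_n)\in\E(P'_s)^n$ of constant length one with $q^{(s)}\zeta=\zeta$, as claimed.

Now $\eta=\sum_js_j\zeta_j$ is a tame vector field of length one. The map $L=(L_n,\dots,L_s)$ takes values in the vector bundle $\bigoplus_{r=n}^s\ell_r^{\oplus N_r}$ over $P'_s$. Up to sign, the Euler class of this bundle is the generator of the top cohomology group of $P'_s$. By Proposition \ref{prop-fix} there is a point $(v,y)$ with $L(v,y)=0$ and $\|\eta(v,y)-v\|<1/(20n)$. At this point $\|\zeta_j-s_j^*v\|<1/(20n)$ for all $j$. By \eqref{eq-p} and Proposition \ref{prop-step}(i), applied at the stages $n,\dots,s$, we also have
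$$\|p_n^{(s)}(v,y)s_j^*v\|\le\frac1{10n}+\sum_{r\ge n}\eps_r\le\frac1{5n}.$$
Since $\|p_n^{(s)}\|\le2$, inequality \eqref{eq-lower} yields, at $(v,y)$,
$$\frac25\le\sum_{j=1}^n\langle p_n^{(s)}\zeta_j,\zeta_j\rangle\le n\Big(\frac1{5n}+\frac2{20n}\Big)=\frac3{10}.$$
This is a contradiction.
\end{proof}

We have now collected everything for our main result.

\begin{thm}\label{thm-main}
There are a countable product $X$ of complex projective spaces and a separable unital continuous C*-algebra bundle $A(X)$, with all fibres isomorphic to $\OO_2$, such that the following hold.
\begin{enumerate}
\item $A(X)$ is $\RKK(X;\cdot,\cdot)$-equivalent to $C(X,\OO_2)$.
\item For every $n$ there is a full hereditary subalgebra $B_n\subseteq A$, with all fibres isomorphic to $\OO_2\otimes\K$, such that $M_n(B_n)$ has no nonzero projection.
\item If $C\subseteq X$ is closed and has nonempty interior, then $A(C)$ is not weakly purely infinite.
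\end{enumerate}
\end{thm}

\begin{proof}
We use the bundle constructed above and Lemma \ref{lem-fibres}. The inclusion $\CC\to\OO_\infty$ is a $\KK$-equivalence and $\KK(\OO_2,\OO_2)=0$. So $A$ is $\RKK$-equivalent to $A\otimes\OO_\infty\cong A\otimes\OO_\infty\otimes\OO_2$, and this bundle is $\RKK$-equivalent to zero, as is $C(X,\OO_2)$. This proves (i).

The element $a_n$ is nonzero in every fibre and the fibres are simple, so $a_n$ is full. A nonzero projection in $M_n(B_n)$ would be nonzero on one of the sets $X'$ of Lemma \ref{lem-noproj}, since these cover $X$. This proves (ii).

For all large $n$, the set $C$ contains one of the sets $X'$ of Lemma \ref{lem-noproj}. If $A(C)$ were weakly purely infinite, then for large $n$ the image of $a_n\otimes1_n$ in $M_n(A(X'))$ would be properly infinite. By Remark \ref{rem-pi}(2) this contradicts Lemma \ref{lem-noproj}.
\end{proof}

\section{Applications to the classification of bundles}

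The topology of $X$ was needed for the proof, but the examples can be moved to a contractible base. We use the same device as D\u ad\u arlat in \cite{Da2}.

\begin{cor}\label{cor-cube}
Let $Q$ be the Hilbert cube.
\begin{enumerate}
\item There is a separable unital continuous bundle over $Q$, with all fibres isomorphic to $\OO_2$, which is $\RKK$-equivalent to $C(Q,\OO_2)$ and is not weakly purely infinite.
\item For every $n$ there is a separable continuous bundle $B$ over $Q$, with all fibres isomorphic to $\OO_2\otimes\K$, such that $M_n(B)$ has no nonzero projection.
\end{enumerate}
\end{cor}

\begin{proof}
Embed $X$ into $Q$. By Blanchard's theorem \cite{Bn}, a separable unital continuous bundle over $X$ with nuclear fibres admits a unital $C(X)$-linear embedding into $C(X,\OO_2)$. We regard $A$ as such a subalgebra and put
$$\tilde A=\{f\in C(Q,\OO_2):f|_X\in A\}.$$
This is a continuous bundle whose fibres are $A_x$ for $x\in X$ and $\OO_2$ elsewhere. It has $A$ as a quotient, so it is not weakly purely infinite. The algebra $\tilde A\otimes\OO_\infty$ is an extension of two separable algebras which absorb $\OO_2$, so it absorbs $\OO_2$ by \cite{TW}. By Theorem \ref{thm-known}(ii) it does so as a bundle, and we conclude as in Theorem \ref{thm-main}(i).

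For (ii) take $B=\{f\in C(Q,\OO_2\otimes\K):f|_X\in B_n\otimes e_{11}\}$. As $Q$ is connected, a nonzero projection in $M_n(B)$ would restrict to a nonzero projection in $M_n(B_n)$.
\end{proof}

Recall from \cite{BK} that a C*-algebra $A$ is \emph{locally purely infinite} if, for every primitive ideal $I$ and every positive $a\notin I$, the algebra $\overline{aAa}$ has a stable C*-subalgebra which is not contained in $I$.

\begin{cor}
The separable nuclear C*-algebra $A$ of Theorem \ref{thm-main} is locally purely infinite but not weakly purely infinite. Every fibre of $A$ absorbs every strongly self-absorbing C*-algebra, but $A$ absorbs none of them.
\end{cor}

\begin{proof}
The primitive ideals of $A$ are the kernels of the evaluations $A\to A_x$. If $a\ge0$ and $a_x\ne0$, then $1\precsim a_x$, so $1\precsim a|_C$ for some closed neighbourhood $C$ of $x$. Since $A$ contains a Cuntz pair, the restriction of $\overline{aAa}$ to $C$ contains a copy of $C(C,\OO_2)$. Hence $\overline{aAa}$ contains $C_0(\operatorname{int}C,\K)$. This proves local pure infiniteness.

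A strongly self-absorbing algebra is simple, separable, unital and nuclear \cite{TW}, so $\OO_2$ absorbs it. It absorbs the Jiang-Su algebra $\mathcal Z$ by \cite{W}. It therefore remains to show that $A$ does not absorb $\mathcal Z$. If it did, its Cuntz semigroup would be almost unperforated \cite{R3}. As $1$ is properly infinite and $a_1$ is full, we have $1\otimes1_{k+1}\precsim1\precsim a_1\otimes1_k$ for some $k$. It would follow that $1\precsim a_1$, so that $B_1$ would contain a nonzero projection.
\end{proof}

Finally we return to the fibrations of \cite{ENO}.

\begin{cor}
The bundle $A(X)$ of Theorem \ref{thm-main} is an $\RKK$-fibration. In fact, its pull-back to every finite dimensional compact metrizable space is trivial. It is also globally $\RKK$-trivial. Nevertheless, $A\otimes\K$ is not locally trivial at any point of $X$.
\end{cor}

\begin{proof}
The pull-backs are separable unital bundles with fibre $\OO_2$ over finite dimensional spaces, and all such bundles are trivial by \cite[Theorem 1.1]{Da1}. Global $\RKK$-triviality is Theorem \ref{thm-main}(i). If $A(C)\otimes\K$ were trivial for a closed set $C$ with nonempty interior, then $A(C)$ would be purely infinite, contrary to Theorem \ref{thm-main}(iii).
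\end{proof}

\begin{remark}
{\bf (1)} The bundles $A\otimes\K$ and $C(X,\OO_2\otimes\K)$ have the same fibres, the same restrictions to finite dimensional closed subsets and the same $\RKK$-class. So no invariant built from these data classifies continuous bundles of stable Kirchberg algebras. The two bundles are distinguished by the order structure of their Cuntz semigroups.

{\bf (2)} The unit of our bundle is properly infinite. We do not know whether a unital continuous bundle with fibre $\OO_2$ can be finite. Nor do we know exactly which compact base spaces force every bundle of Kirchberg algebras to be purely infinite. By \cite{BK} the finite dimensional ones do, and by the proof of Corollary \ref{cor-cube} those containing a Hilbert cube do not.
\end{remark}

\end{document}
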